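\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title{Chains of vertex couplings in a constant electric field:
singular spectrum of the Kronig--Penney model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the operator $-\frac{\D^2}{\D x^2}-Fx$, $F>0$, on the line with the same
self-adjoint vertex coupling at every integer. This covers the $\delta$ and
$\delta'$ interactions and the couplings produced by singularly scaled
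potentials. We show that absolutely continuous spectrum occurs only if, up to a
gauge transformation, the coupling is trivial, or it is a $\delta$ interaction
and $F\in\pi^2\mathbb{Q}$. In particular, the Kronig--Penney model of strength
$\lambda\ne0$ has purely singular spectrum for every irrational $F/\pi^2$. If the
irrationality exponent of $F/\pi^2$ is less than three, we prove that at almost
every energy the amplitudes of solutions behave like $x^{\pm\lambda^2/(8F)+o(1)}$,
as they do in the random model. After almost any change of one coupling constant
the spectrum is then pure point for $F<\lambda^2/2$, and singular continuous off a
discrete set for $F>\lambda^2/2$.
\end{abstract}

\section{Introduction}

A quantum graph is specified by its edges and by the conditions which tie the
wave functions together at its vertices; the theory is surveyed in \cite{BK}.
Already at a vertex $n$ of degree two there are four parameters to choose
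\cite{AGHH}. Unless the edges are disconnected, the conditions read
\begin{equation}\label{coupling}
\begin{pmatrix}\psi(n+)\\ \psi'(n+)\end{pmatrix}
=\ee^{\ii\phi}\Lambda\begin{pmatrix}\psi(n-)\\ \psi'(n-)\end{pmatrix},
\qquad \Lambda\in SL(2,\R),\quad\phi\in\R .
\end{equation}
A basic task is to understand which physical differences this freedom encodes.

One part of the answer comes from approximations. Exner and Manko \cite{EM},
extending results on the line such as \cite{GH}, found the limits of resonant
potentials scaled like $\varepsilon^{-2}Q(x/\varepsilon)$ on star graphs. For two
edges these are couplings with $\Lambda_{12}=0$. They distinguished their limits
from the $\delta'$ interaction by high-energy scattering, which divides the
couplings (\ref{coupling}) into three classes. The $\delta$ interaction becomes
transparent at high energies, the couplings with $\Lambda_{12}\ne0$ become opaque,
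and the remaining limits of \cite{EM} stay partially transparent.

The other part of the answer concerns the spectral consequences. The classical
test is the Wannier--Stark problem: one repeats the coupling periodically and
applies a constant field $F$, which drives the particle to high kinetic energies.
For a periodic potential in $L^1\cap H^{-1/2}$ the absolutely continuous spectrum
fills the real line \cite{Pe}. For the $\delta'$ interaction it is empty, as shown
by Avron, Exner and Last \cite{AEL,Ex}. The array of $\delta$ interactions, that
is, the Kronig--Penney operator
\begin{equation}\label{KP}
-\frac{\D^2}{\D x^2}-Fx+\lambda\sum_{n\in\Z}\delta(x-n),
\end{equation}
lies on the borderline, and its spectral type is a long-standing problem. Ao
\cite{Ao} predicted a transition from point to continuous spectrum as the field
grows, and Buslaev \cite{Bu} proposed an effective discrete model. A transition is
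known when the coupling constants are \emph{random} \cite{DSS}; for centered
couplings of variance $\lambda^2$, Frank and Larson \cite{FL} located it at
$F=\lambda^2/2$. The same paper contains the strongest result on (\ref{KP}) known
to us: if $F\in\pi^2\mathbb{Q}$, the absolutely continuous spectrum is $\R$ and
the singular continuous spectrum is empty. The irrational case was left open.

Here we prove that (\ref{KP}) with $\lambda\neq0$ has no absolutely continuous
spectrum for \emph{any} irrational $F/\pi^2$. Together with a short argument for
the other two classes, this decides the question for every coupling and every
field. Under a Diophantine condition satisfied by almost all $F$ we also find the
exact growth rate of solutions, and we obtain the transition at $F=\lambda^2/2$
for almost every value of the coupling constant at a single vertex.

The first step is a reduction to matrices with entries of size $l^{-1/2}$ and
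cubic phases. It is a version of the coarse graining in \cite{Bu,FL}, and we prove
it in the form we need. The main step is a law of large numbers for the products
of these matrices, in which the only random variable is the energy. The
Szeg\H{o}--Verblunsky identity \cite{Si} gives the mean growth. We show that the
contributions of distant scales occupy different frequency bands as functions of
the energy, and we use a divisor estimate of Nair and Tenenbaum \cite{NT} to
prevent them from concentrating on small sets. The results are stated in the next
section as Theorems~\ref{thm:ac}--\ref{thm:trans} and proved in the three sections
after it.

\section{Preliminaries and main results}

We regard the line as a chain graph with the vertex set $\Z$ and impose
(\ref{coupling}) at every vertex. Multiplication by a unimodular step function
removes $\phi$ and allows us to change the sign of $\Lambda$, so we put $\phi=0$.
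Disconnecting couplings give pure point spectrum and need no discussion. The
$\delta$ interaction of strength $\lambda$ corresponds to
\[
\Lambda_\lambda:=\begin{pmatrix}1&0\\ \lambda&1\end{pmatrix}.
\]
For $F>0$ let $H\psi=-\psi''-Fx\psi$, defined on the functions which are of class
$H^2$ on each edge, satisfy (\ref{coupling}), and obey $\psi,H\psi\in L^2(\R)$.

A \emph{solution} at the energy $E\in\R$ is a real function satisfying
$-\psi''-Fx\psi=E\psi$ on the edges and (\ref{coupling}) at the vertices. For
$x>-E/F$ we define the local momentum and the \emph{amplitude} of a solution by
\[
k(x):=\sqrt{Fx+E},\qquad \zeta:=k^{1/2}\psi-\ii k^{-1/2}\psi' .
\]
The Wronskian of two solutions equals $\im\zeta_1\bar\zeta_2$ and is constant.
Hence the \emph{transfer matrix} $\TT(n',n)$, which maps
$(\zeta,\bar\zeta)^\top(n-)$ to $(\zeta,\bar\zeta)^\top(n'-)$, belongs to
$SU(1,1)$. This group is unitarily conjugate to $SL(2,\R)$, and each of its
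elements has the same norm as its inverse.

\begin{lem}\label{lem:basic}
The operator $H$ is self-adjoint, and its Dirichlet realization on a left
halfline has discrete spectrum. For large $n$, locally uniformly in $E$, every
solution satisfies
\begin{equation}\label{cell}
\zeta((n+1)-)=\ee^{\ii\int_n^{n+1}k}\,\zeta(n+)+\OO(n^{-3/2})|\zeta(n+)|,
\qquad
\int_n^{n+1}\!\psi^2\asymp\frac{|\zeta(n+)|^2}{\sqrt n},
\end{equation}
and $|\zeta(x)|\asymp|\zeta(n+)|$ on $(n,n+1)$.
\end{lem}
\begin{proof}
In $L^2(n,n+1)$ we have
$\|\psi'\|^2\le C\|\psi\|(\|\psi''\|+\|\psi\|)\le C(1+|n|)\|\psi\|^2$. Two
solutions with Wronskian one therefore obey
$\|\psi_1\|^2+\|\psi_2\|^2\ge c(1+|n|)^{-1/2}$. This is not summable, so both ends
are in the limit-point case. The vertex terms of the quadratic form are bounded by
$C\sum|\psi(n\pm)|^2$ and are thus infinitesimally small with respect to the
kinetic energy. Since $-Fx\to+\infty$ on the left, the second claim follows.

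On an edge we have $\zeta'=\ii k\zeta+\frac{k'}{2k}\bar\zeta$. Thus
$y(x)=\ee^{-\ii\int_n^xk}\zeta(x)$ solves
$y'=\frac{k'}{2k}\ee^{-2\ii\int_n^xk}\bar y$, where $k'/k=\OO(1/n)$. An
integration by parts gives $y(x)=y(n)+\OO(n^{-3/2})|y(n)|$. The remaining claims
follow, because $\psi=k^{-1/2}\operatorname{Re}\zeta$.
\end{proof}

Our first result determines when absolutely continuous spectrum is present.

\begin{thm}\label{thm:ac}
Let $F>0$ and $\Lambda\in SL(2,\R)$. Then $\sigma_{\rm ac}(H)\neq\emptyset$ if and
only if $\Lambda=\pm\Lambda_\lambda$ for some $\lambda\in\R$ and either
$\lambda=0$ or $F\in\pi^2\mathbb{Q}$. In particular, the operator (\ref{KP}) has
purely singular spectrum whenever $\lambda\ne0$ and $F/\pi^2$ is irrational.
\end{thm}

The \emph{irrationality exponent} of an irrational number $y$ is the supremum of
those $s$ for which $|y-a/q|<q^{-s}$ holds for infinitely many fractions $a/q$. It
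does not change under inversion or multiplication by a nonzero rational. It equals
two for almost every $y$ and for every algebraic irrational.

\begin{thm}\label{thm:growth}
Let $\Lambda=\Lambda_\lambda$ with $\lambda\ne0$, and let $F/\pi^2$ be irrational
with irrationality exponent less than three. Then for almost every $E$ there is a
solution with
\[
|\zeta(x)|=x^{-\lambda^2/(8F)+o(1)},\qquad x\to+\infty,
\]
and every solution independent of it has $|\zeta(x)|=x^{\lambda^2/(8F)+o(1)}$.
\end{thm}

Let $H_g$ be the operator (\ref{KP}) with the coupling constant at the origin
changed to $\lambda+g$. Denote by $\Sigma$ the discrete spectrum of its Dirichlet
realization on $(-\infty,0)$, which does not depend on $g$.

\begin{thm}\label{thm:trans}
Under the assumptions of Theorem~\ref{thm:growth} we have $\sigma(H_g)=\R$, and the
following holds for almost every $g\in\R$. If $F<\lambda^2/2$, the spectrum of
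$H_g$ is pure point. If $F>\lambda^2/2$, it is purely singular continuous in
$\R\setminus\Sigma$.
\end{thm}

\begin{rems}{\rm
(a) The ``if'' part of Theorem~\ref{thm:ac} is classical for $\lambda=0$, and for
$F\in\pi^2\mathbb{Q}$ it is the result of \cite{FL} quoted above. The $\delta'$
case is due to \cite{AEL,Ex}.

(b) By \cite{Pe}, a periodic array of the bounded potentials of \cite{EM} has
absolutely continuous spectrum $\R$ for all $\varepsilon,F>0$.
Theorem~\ref{thm:ac} says exactly which of the limit couplings retain it.

(c) Theorems~\ref{thm:ac} and \ref{thm:growth} concern the strictly periodic
chain, whereas Theorem~\ref{thm:trans} needs the averaging parameter $g$. We do
not decide between point and singular continuous spectrum for $g=0$, nor at
$F=\lambda^2/2$.}
\end{rems}

In the proofs $E$ ranges over a fixed compact interval, and the integers $n$, $l$,
$M$, $K$ are large. The positive constants $C,c$ are independent of these
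quantities and may change from line to line. We write $e(t)=\ee^{2\pi\ii t}$, and
$\langle t\rangle$ is the distance from $t$ to $\Z$.

\section{Reduction to a discrete system}

In this section and the next one $\Lambda=\Lambda_\lambda$ with $\lambda\ne0$. We
put
\begin{equation}\label{alpha}
\kappa:=\frac{\lambda^2}{2F},\quad \beta:=\frac{\pi^2}{3F},\quad
\tau:=\frac{\lambda-E}{F},\qquad
\alpha_l:=\frac{\lambda\,\ee^{-3\pi\ii/4}}{\sqrt{2Fl}}\,e(\beta l^3+\tau l),
\end{equation}
so that $|\alpha_l|^2=\kappa/l$. For $v\in\mathbb{C}$ and $t\in\R$ let
\[
B(v):=\exp\begin{pmatrix}0&v\\ \bar v&0\end{pmatrix},\qquad
D(t):=\begin{pmatrix}\ee^{\ii t}&0\\0&\ee^{-\ii t}\end{pmatrix}.
\]
Taylor's formula gives, for $|v|,|w|,|t|\le1$,
\begin{equation}\label{BCH}
\begin{aligned}
B(v)B(w)&=B(v+w)D(\im v\bar w)+\OO\big(|v|(|v|+|w|)^2\big),\\
D(t)B(v)&=B(v)D(t)+\OO(|t||v|).
\end{aligned}
\end{equation}
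With a sequence $(v_n)$ and an interval $I$ of integers we associate the
\emph{sum} and the \emph{area},
\[
S_I:=\sum_{n\in I}v_n,\qquad A_I:=\sum_{m,n\in I,\ m<n}\im v_n\bar v_m .
\]
If $I$ is split into a left part $I'$ and a right part $I''$, then
\begin{equation}\label{chen}
S_I=S_{I'}+S_{I''},\qquad A_I=A_{I'}+A_{I''}+\im S_{I''}\overline{S_{I'}} .
\end{equation}
In matrix products, factors with larger indices stand to the left. Suppose that
all products of consecutive members of a finite sequence of matrices have norm at
most $G\ge1$, and that the members are perturbed by matrices whose norms add up to
$\epsilon$. Expanding, we see that each such product changes by at most
\begin{equation}\label{pert}
G\,(\ee^{G\epsilon}-1).
\end{equation}

Put $u:=\lambda/(2k)$ and $\varphi:=\frac{2}{3F}k^3-\frac\lambda Fk$, so that
$\varphi'=k-u$. At a vertex the amplitude changes from $\zeta$ to
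$\zeta-\ii u(\zeta+\bar\zeta)$. We have $\ee^{\ii u}(1-\ii u)=1+u^2/2+\OO(u^3)$ and
$\int_n^{n+1}u=u(n)+\OO(n^{-3/2})$. Hence (\ref{cell}) yields
\begin{equation}\label{onestep}
D(-\varphi(n+1))\,\TT(n+1,n)\,D(\varphi(n))=B(v_n)+\OO(n^{-3/2}),
\end{equation}
where
\[
v_n:=h(n)\ee^{-\ii\Gamma(n)},\qquad \Gamma:=\frac{4k^3}{3F},\qquad
h:=-\ii u\exp\Big(\ii u+\frac{2\ii\lambda k}{F}\Big).
\]
Note that $\Gamma'=2k$ and $\Gamma''=F/k$, and that $h^{(j)}=\OO(l^{-1-j})$ where
$k\asymp l$.

The phases resonate at the points $x_l=(\pi^2l^2-E)/F$, where $k=\pi l$. We
therefore group the vertices into windows
\[
W_l:=[N_l,N_{l+1})\cap\Z,\qquad N_l:=\lceil\pi^2(l-\tfrac12)^2/F\rceil .
\]
Then $|W_l|\asymp l$ and $k(N_l)=\pi(l-\frac12)+\OO(1/l)$.

We use two standard bounds \cite[Ch.~2]{GK} for $\sum e(f(n))$ over an interval of
length $\OO(l)$. If $f'$ is monotone and $\langle f'\rangle\ge d$, the sum is
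$\OO(1/d)$. If $|f''|\asymp1/l$, it is $\OO(\sqrt l)$. We call them the first and
the second derivative test. By partial summation, inserting the weight $h$
multiplies these bounds by $\OO(1/l)$.

\begin{lem}\label{lem:window}
There are numbers $\rho_l=\OO(1/l)$ such that
\[
S_{W_l}=\alpha_l+\rho_{l+1}-\rho_l+\OO(l^{-3/2}),\qquad
A_{W_l}=\OO(l^{-3/2}\log l).
\]
\end{lem}
\begin{proof}
Choose a smooth $\chi$ supported in $[-\frac23,\frac23]$ with
$\sum_{j\in\Z}\chi(\cdot-j)=1$; then $\chi=1$ on $[-\frac13,\frac13]$. For real $s$
with $|s-l|\le\frac12$, Poisson summation gives
\[
\sum_n\chi\Big(\frac{k(n)}\pi-s\Big)v_n\,e(sn)
=\sum_{m\in\Z}\int\chi\Big(\frac k\pi-s\Big)h\,\ee^{-\ii\Gamma}e((s+m)x)\,\D x .
\]
After the substitution $x=x_s+ly$ these are oscillatory integrals with the large
parameter $l$ and uniformly smooth amplitudes of bounded support. For $m\ne0$ we
have $|s+m-k/\pi|\ge|m|/3$, and two integrations by parts give $\OO((lm)^{-2})$.
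For $m=0$ there is one uniformly nondegenerate stationary point, $x=x_s$. It
contributes
$h(x_s)\,\pi\sqrt{2s/F}\,\ee^{-\ii\pi/4-\ii\Gamma(x_s)}e(sx_s)+\OO(l^{-3/2})$.
Therefore
\begin{equation}\label{stat}
\sum_n\chi\Big(\frac{k(n)}\pi-s\Big)v_n\,e(sn)=\alpha_s+\OO(l^{-3/2}),
\end{equation}
with $\alpha_s$ given by (\ref{alpha}). Put
\[
\rho_l:=\sum_n\Big(\mathbf{1}_{n<N_l}-\sum_{j<l}\chi\Big(\frac{k(n)}\pi-j\Big)\Big)v_n .
\]
The weight is supported where $l-\frac23\le k/\pi\le l-\frac13$, so
$\rho_l=\OO(1/l)$ by the first derivative test. The first claim is now
(\ref{stat}) with $s=l$.

For the second claim let $V(t):=\sum_{n\in W_l}v_ne(nt)$. Since the principal value
of $\int_{-1/2}^{1/2}e(jt)\cot\pi t\,\D t$ is $\ii\operatorname{sgn}j$, we have
\begin{equation}\label{area}
-2A_{W_l}=\mathrm{p.v.}\int_{-1/2}^{1/2}\Big(|V(t)|^2-\frac\kappa l\Big)\cot\pi t\,\D t .
\end{equation}
The second derivative test gives $|V|\le Cl^{-1/2}$. Let $d:=\frac12-|t|$. If
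$d\ge l^{-1/2}$, we compare $V(t)$ with (\ref{stat}) for $s=l+t$. On the support of
$\mathbf{1}_{W_l}-\chi(k/\pi-s)$ we have $\langle s-k/\pi\rangle\ge cd$, so the
difference is $\OO(1/(ld))$. It follows that
\[
\big||V(t)|^2-\kappa/l\big|\le Cl^{-3/2}/d ,
\]
and for $d<l^{-1/2}$ this bound is trivial. As the cotangent vanishes at
$t=\pm\frac12$, the part $|t|>l^{-2}$ of (\ref{area}) is $\OO(l^{-3/2}\log l)$.
Finally, $|V|^2$ is a trigonometric polynomial of degree $\OO(l)$ and size
$\OO(1/l)$. Its derivative is bounded by Bernstein's inequality, so the part
$|t|\le l^{-2}$ is $\OO(l^{-2})$.
\end{proof}

\begin{prop}\label{prop:red}
The matrices $\TT(n,N_l)$, $N_l\le n\le N_{l+1}$, are uniformly bounded. With the
bounded matrices $U_l:=D(\varphi(N_l))B(\rho_l)$ we have
\[
\widetilde B_l:=U_{l+1}^{-1}\,\TT(N_{l+1},N_l)\,U_l=B(\alpha_l)+\OO(l^{-4/3}).
\]
\end{prop}
\begin{proof}
Split $W_l$ at $n_*=\lceil x_l\rceil$ into $W'=[N_l,n_*)$ and $W''=[n_*,N_{l+1})$.
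For $N_l\le n\le n_*$ let $Q_n:=\sum_{N_l\le m<n}v_m$. We estimate the terms with
$|m-n_*|\le\sqrt l$ trivially and the others by the first derivative test. This
gives
\[
|Q_n|\le C(\sqrt l+|n-n_*|)^{-1}.
\]
By (\ref{BCH}),
\[
B(Q_{n+1})^{-1}B(v_n)B(Q_n)=D(\im v_n\bar Q_n)
+\OO\big(l^{-1}(\sqrt l+|n-n_*|)^{-2}\big).
\]
The matrices $D$ are unitary and the errors add up to $\OO(l^{-3/2})$. Hence the
partial products of the $B(v_n)$ within $W'$ are bounded, and the full product is
$B(S_{W'})D(A_{W'})+\OO(l^{-3/2})$. Here $S_{W'}=\OO(l^{-1/2})$ and
$|A_{W'}|\le\sum|v_nQ_n|\le Cl^{-1}\log l$.

On $W''$ we argue in the same way with $Q_n:=-\sum_{n\le m<N_{l+1}}v_m$ and obtain
$D(A_{W''})B(S_{W''})+\OO(l^{-3/2})$. By (\ref{BCH}), (\ref{chen}) and
Lemma~\ref{lem:window},
\begin{align*}
\prod_{n\in W_l}B(v_n)&=B(S_{W_l})D(A_{W_l})+\OO(l^{-3/2}\log l)\\
&=B(\rho_{l+1})B(\alpha_l)B(-\rho_l)+\OO(l^{-3/2}\log l).
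\end{align*}
The errors in (\ref{onestep}) add up to $\OO(l^{-2})$ over the window, and
(\ref{pert}) completes the proof.
\end{proof}

\section{Growth of the transfer matrices}

From now on intervals consist of positive integers, and $S_I$, $A_I$ refer to the
sequence $(\alpha_l)$. We study
\[
T_I:=\prod_{l\in I}B(\alpha_l)=\begin{pmatrix}a_I&b_I\\ \bar b_I&\bar a_I\end{pmatrix},
\qquad Y_I:=\log|a_I|,
\]
as functions of $\tau\in\R/\Z$, or of $z=e(\tau)$. Since $|a_I|^2-|b_I|^2=1$,
\[
0\le Y_I\le\log\|T_I\|\le Y_I+\log2 .
\]
Integrals and the norms $\|\cdot\|_p$ are taken in $\tau$. We write
$f^\circ=f-\int f$, and $P_r$ is the Poisson operator, with the multiplier
$r^{|m|}$. We shall often use the following observation:
\begin{equation}\label{onesided}
f\le f_1,\quad f_1\ge0\qquad\Longrightarrow\qquad
\|f\|_1\le2\|f_1\|_1+\Big|\int f\Big| .
\end{equation}

The first lemma exploits analyticity in $z$. Its part (i) is the
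Szeg\H{o}--Verblunsky identity.

\begin{lem}\label{lem:analytic}
Let $I=(M,N]$ be split into a left part $I'$ and a right part $I''$, and let
$\frac12\le r<1$. Then
\begin{itemize}
\item[(i)] $\int Y_I=\sum_{l\in I}\log\cosh|\alpha_l|=\frac\kappa2\log\frac NM+\OO(1/M)$;
\item[(ii)] $\|Y_I-Y_{I'}-Y_{I''}\|_1\le2\log2$;
\item[(iii)] $\|P_r(Y_I-Y_{I'}-Y_{I''})\|_1\le2\kappa/(M(1-r))$;
\item[(iv)] $\|Y_I-P_rY_I\|_1\le2N(1-r)$.
\end{itemize}
\end{lem}
\begin{proof}
We have $a_I=a_{I''}a_{I'}+b_{I''}\bar b_{I'}$ and
$b_I=a_{I''}b_{I'}+b_{I''}\bar a_{I'}$. By induction, $a_I$ is a polynomial in $z$
of degree less than $|I|$, and the frequencies of $b_I$ lie in $I$. Consider the
rational functions given on the circle by
\[
f_I:=z^{-M}b_I/a_I,\qquad g_I:=z^{N}\bar b_I/a_I .
\]
There $|f_I|^2=|g_I|^2=1-|a_I|^{-2}<1$, and
\begin{equation}\label{split}
a_I=a_{I'}a_{I''}(1+f_{I''}g_{I'}).
\end{equation}
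Induction and the maximum principle show that $a_I$ has no zeros in the closed
unit disc, so $f_I$ and $g_I$ are analytic there. Since $f_{I''}(0)=0$, we get
$a_I(0)=\prod\cosh|\alpha_l|$. The mean value property gives (i). Formula
(\ref{split}) and (\ref{onesided}) then give (ii).

A direct computation shows that
\[
f_I-f_{I'}=\frac{z^{-M}b_{I''}}{a_Ia_{I'}},\qquad
g_I-g_{I''}=\frac{z^{N}\bar b_{I'}}{a_Ia_{I''}} .
\]
These functions vanish at the origin at least to the orders $|I'|$ and $|I''|$,
respectively. Thus the first $j$ Taylor coefficients of $f_I$ or $g_I$ are those of
the corresponding function for a subinterval $I_0$ of length at most $j$. The sum
of their squared moduli is therefore at most
\[
\int(1-|a_{I_0}|^{-2})\le2\int Y_{I_0}\le\kappa j/M .
\]
Partial summation gives $\|P_rf_I\|_2^2,\ \|P_rg_I\|_2^2\le\kappa/(M(1-r))$, and the
same bounds hold for $I'$ and $I''$. By (\ref{split}), the function in (iii) equals
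$\log|1+f_{I''}g_{I'}|$ evaluated at $rz$. It has mean zero and does not exceed
$|P_rf_{I''}|\,|P_rg_{I'}|$, which proves (iii).

Finally, every zero $z_0$ of $a_I$ satisfies
$|rz-z_0|^2-r|z-z_0|^2=(1-r)(|z_0|^2-r)\ge0$ for $|z|=1$. Hence
$Y_I\le P_rY_I+\frac N2\log\frac1r$, and (\ref{onesided}) gives (iv).
\end{proof}

Next we control $T_I$ by sums and areas. The idea comes from the theory of rough
paths \cite{Ly,CLL}; compare also \cite{CK}. Call the intervals
$(j2^m,(j+1)2^m]$, $j\ge1$, $m\ge0$, \emph{dyadic}. Given $\sigma>0$, put for a
dyadic $I$
\[
w_I:=|S_I|+|A_I|^{1/2},\qquad
\Omega_I:=\sum_{I_0\subset I\ \rm dyadic}\Big(\frac{|I|}{|I_0|}\Big)^{\sigma}w_{I_0}^3 .
\]

\begin{lem}\label{lem:rough}
For every dyadic $I$ and every $\tau$,
\[
\max_{I_0\subset I}\log\|T_{I_0}\|\le C(1+\Omega_I),\qquad
Y_I\le\tfrac12|S_I|^2+C\Omega_I ,
\]
where the maximum runs over all subintervals.
\end{lem}
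\begin{proof}
Let $\epsilon_I:=\|T_I-B(S_I)D(A_I)\|$. We claim that there are $C_0$ and
$\omega\in(0,1)$ such that
\begin{equation}\label{small}
\Omega_I\le\omega\quad\Longrightarrow\quad\epsilon_I\le C_0\Omega_I .
\end{equation}
For singletons $\epsilon_I=0$. Otherwise let $I'$, $I''$ be the halves of $I$, so
that $\Omega_I=w_I^3+2^\sigma(\Omega_{I'}+\Omega_{I''})$. If the claim holds for the
halves, then (\ref{BCH}) and (\ref{chen}) give
\begin{align*}
\epsilon_I&\le(\epsilon_{I'}+\epsilon_{I''})(1+C\omega^{1/3}+C_0\omega)+C(w_{I'}^3+w_{I''}^3)\\
&\le\big[2^{-\sigma}C_0(1+C\omega^{1/3}+C_0\omega)+C\big]\Omega_I
\end{align*}
with an absolute constant $C$. The induction closes if we first choose $C_0$ large
and then $\omega$ small.

If $\Omega_I\le\omega$, then (\ref{small}) gives
$|a_I|\le\cosh|S_I|+C_0\Omega_I$, which implies the second inequality. It also
gives
\[
\log\|T_{I_0}\|\le C\Omega_{I_0}^{1/3}\le C(|I_0|/|I|)^{\sigma/3}
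\]
for dyadic $I_0\subset I$. An initial segment of $I$ is a disjoint union of dyadic
intervals of distinct lengths, so the product over it is bounded. Taking
quotients, we see that the products over all subintervals are bounded.

If $\Omega_I>\omega$, partition $I$ into the maximal dyadic intervals $I_0$ which
are singletons or satisfy $\Omega_{I_0}\le\omega$. Unless $I$ is a singleton, the
parent of each of them has $\Omega>\omega$. Their number is therefore at most
\[
1+2\omega^{-1}\sum_{I_1\subset I\ \rm dyadic}\Omega_{I_1}\le C\Omega_I .
\]
Each contributes a bounded factor, and both inequalities follow.
\end{proof}

We come to the arithmetic input. Fix $\eta\in(0,\frac1{10}]$. We call a power of
two $M$ \emph{good} if there is a reduced fraction $a/q$ with
\[
|6\beta-a/q|\le q^{-2},\qquad M^{1+2\eta}\le q\le M^{2-2\eta}.
\]
We write $L:=\log M$. Below, $\varepsilon\in(0,1)$ is arbitrary, and constants may
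depend on $\eta$ and $\varepsilon$.

The law of large numbers will involve only about $L$ scales, so we can afford to
lose only a small power of $L$. For this reason we work with Hooley's function
\[
\Delta(n):=\max_{y\in\R}\#\{m:\ m\mid n,\ \ee^y<m\le\ee^{y+1}\}
\]
in place of the divisor function $d(n)$. It satisfies $\Delta(mn)\le d(m)\Delta(n)$
and $\sum_{n\le x}\Delta(n)\le Cx(\log x)^\varepsilon$ for $x\ge2$; see
\cite{HT,KT}. Theorem~1 of \cite{NT}, applied to $\Delta$ and a linear polynomial,
says the following. For each $\delta\in(0,1)$ there are $C,c_0$ such that
\[
\sum_{x<j\le2x}\Delta(|qj+b|)\le Cx
\prod_{\substack{\ell\le x\ {\rm prime}\\ \ell\nmid q}}\Big(1-\frac1\ell\Big)
\sum_{n\le x}\frac{\Delta(n)}n
\]
for coprime integers $q\ge1$, $b>-q$ and all $x\ge c_0(q+|b|)^\delta$. The product
is at most $C(q/\phi(q))/\log x$, where Euler's function obeys
$q/\phi(q)\le C\log\log3q$. We sum over dyadic ranges above $\sqrt Z$ and use
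$d(n)=n^{o(1)}$ below. This gives, for any fixed $s$ and large $Z$,
\begin{equation}\label{NT}
\sum_{j=1}^{Z}\Delta(qj+b)\le CZ(\log Z)^\varepsilon
\qquad\text{if }\gcd(q,b)=1,\ b>-q,\ q+|b|\le Z^s .
\end{equation}

\begin{lem}\label{lem:arith}
If $M$ is good, $1\le X\le4M^2$ and $1/M\le\delta\le1$, then
\[
\mathcal{N}(X,\delta):=\sum_{n\le X,\ \langle6\beta n\rangle\le\delta}\Delta(n)
\le CL^\varepsilon\delta\,(X+M^{2-\eta}).
\]
\end{lem}
\begin{proof}
Let $Z=\lceil M^\eta\rceil$, and cover $(0,X]$ by at most $X/(qZ)+1$ consecutive
segments of length $qZ\le2M^{2-\eta}$. On one segment $6\beta n-an/q$ varies by at
most $Z/q\le2\delta$. The condition $\langle6\beta n\rangle\le\delta$ thus forces
$an\equiv y\pmod q$ for some $y$ in a set of $\OO(q\delta)$ consecutive integers.

For each $y$, the corresponding $n$ form a progression with difference $q$ and $Z$
terms, on which $\gcd(n,q)=\gcd(y,q)=:m$. Since $\Delta(n)\le d(m)\Delta(n/m)$,
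the bound (\ref{NT}) shows that this progression contributes at most
$Cd(m)ZL^{\varepsilon/2}$. Finally, $q\delta\ge M^{2\eta}$ gives
\[
\sum_yd(\gcd(y,q))\le C\sum_{m\mid q}\Big(\frac{q\delta}m+1\Big)\le Cq\delta\log\log q .
\]
So each segment contributes at most $CqZ\delta L^\varepsilon$.
\end{proof}

We now fix $\sigma:=\eta/16$. For a power of two $J\le M$ let $\mathcal{D}_J$ be the
partition of $(M,2M]$ into dyadic intervals of length $J$.

\begin{lem}\label{lem:moment}
There is a $p\in(1,\frac43)$, depending only on $\eta$, such that for good $M$
\[
\Big\|\sum_{I\in\mathcal{D}_J}\Omega_I\Big\|_p\le CL^\varepsilon(J/M)^{2\sigma}.
\]
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{fourth}
\sum_{I\in\mathcal{D}_J}\|S_I\|_4^4\le CL^\varepsilon(J/M)^{\eta/2}.
\end{equation}
Let $R_s(\tau):=\sum_{j=1}^{2J}e(\beta(s+j)^3+\tau j)$. By partial summation and
M.~Riesz's theorem on partial sums, $\|S_I\|_4\le CM^{-1/2}\|R_s\|_4$ whenever
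$I\subset(s,s+2J]$. For $I=(s_0,s_0+J]$ we average over $s_0-J<s\le s_0$. Choose a
Schwartz function $\varpi\ge0$ with $\varpi\ge1$ on $[0,2]$ whose Fourier transform
is supported in $[-1,1]$. The left-hand side of (\ref{fourth}) is then at most
\[
CM^{-2}J^{-1}\sum_{s\in\Z}\varpi(s/M)\|R_s\|_4^4 .
\]
Here
\[
\|R_s\|_4^4=\sum e\big(6\beta mm'(s+j)+3\beta mm'(m+m')\big),
\]
summed over all $j,m,m'$ for which $j$, $j+m$, $j+m'$ and $j+m+m'$ lie in $[1,2J]$.
By Poisson summation, $\sum_s\varpi(s/M)e(ts)$ is $\OO(M)$ and vanishes unless
$\langle t\rangle\le1/M$. We thus obtain the bound
\[
\frac CM\Big(J+\#\{1\le m,m'\le2J:\ \langle6\beta mm'\rangle\le1/M\}\Big).
\]
A number $n\le4J^2$ has at most $(2+\log(4J^2/n))\Delta(n)$ divisors in
$[n/(2J),2J]$. By Lemma~\ref{lem:arith} the number of pairs is therefore at most
\[
2\mathcal{N}(4J^2,1/M)+\int_1^{4J^2}\mathcal{N}(X,1/M)\frac{\D X}X
\le CL^\varepsilon\Big(\frac{J^2}M+LM^{1-\eta}\Big).
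\]
Since $1\le J\le M$, this proves (\ref{fourth}).

The area $A_I$ is the imaginary part of the positive-frequency part of $|S_I|^2$.
Riesz's theorem thus gives $\|w_I\|_j\le C\|S_I\|_j$ for $j=3,4$. Put
$\Phi_J:=\sum_{I\in\mathcal{D}_J}w_I^3$. From $\sum_I\|S_I\|_2^2\le\kappa$,
(\ref{fourth}) and H\"older's inequality we get
\begin{align*}
\|\Phi_J\|_1&\le C\sum_I\|S_I\|_2\|S_I\|_4^2\le CL^\varepsilon(J/M)^{\eta/4},\\
\|\Phi_J\|_{4/3}&\le C\sum_I\|S_I\|_4^3\le CL^\varepsilon(M/J)^{1/4}.
\end{align*}
Interpolation gives $\|\Phi_J\|_p\le CL^\varepsilon(J/M)^{2\sigma}$ for $p$ close to
one. It remains to use
$\sum_{I\in\mathcal{D}_J}\Omega_I=\sum_{J'\le J}(J/J')^\sigma\Phi_{J'}$, where $J'$
runs over powers of two.
\end{proof}

Let $X_\nu$ be the maximum of $\log\|T_I\|$ over the subintervals $I$ of
$(2^\nu,2^{\nu+1}]$. Lemmata~\ref{lem:rough} and \ref{lem:moment} with $J=M$ yield
\begin{equation}\label{Xnu}
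\|X_\nu\|_p\le C\nu^\varepsilon\qquad\text{if $2^\nu$ is good.}
\end{equation}
By Lemma~\ref{lem:analytic}(iv), $Y_{(M,2M]}$ has almost no frequencies far above
$M$. We show next that it has almost no nonzero frequencies far below $M$.

\begin{lem}\label{lem:low}
Let $s:=1/\sigma$. If $M$ is good and $1-r\ge L^{4s}/M$, then
\[
\|P_rY^\circ_{(M,2M]}\|_1\le C/L .
\]
\end{lem}
\begin{proof}
The $P_r$ form a semigroup of contractions, so we may assume $1-r=L^{4s}/M$. Take a
power of two $J\asymp ML^{-s}$; the sums over $I$ below run over $\mathcal{D}_J$.
Repeated use of Lemma~\ref{lem:analytic}(iii) gives
\[
\Big\|P_r\Big(Y_{(M,2M]}-\sum Y_I\Big)\Big\|_1\le CL^{-3s}.
\]
The function $\sum(Y_I-\frac12|S_I|^2)$ has mean $\OO(1/M)$, and by
Lemma~\ref{lem:rough} it does not exceed $C\sum\Omega_I$. By (\ref{onesided}) and
Lemma~\ref{lem:moment} its $L^1$ norm is at most $CL^{\varepsilon-2}$.

It remains to treat $\sum P_r(|S_I|^2)^\circ$. For $m\ge1$ the $m$-th Fourier
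coefficient of $|S_I|^2$ is bounded by $\kappa$. It is an exponential sum over $l$
with a monotone weight of size $\OO(1/M)$ and a quadratic phase with the leading
term $3\beta ml^2$. By partial summation and Weyl differencing, its squared modulus
is at most
\[
CM^{-2}\Big(M+\sum_{m'=1}^M\min\big(M,\langle6\beta mm'\rangle^{-1}\big)\Big).
\]
Put $m_0:=ML^{1-4s}$, so that $\sum_{m>m_0}r^{2m}\le C/M$. For $m\le m_0$ we collect
the terms with $mm'=n$ and use $d(n)\le CL\Delta(n)$. With $\delta$ running over the
numbers $2^j/M\le1$, $j\ge0$, Lemma~\ref{lem:arith} gives
\[
\|P_r(|S_I|^2)^\circ\|_2^2\le\frac CM+\frac C{M^2}
\Big(m_0M+L\sum_\delta\frac{\mathcal{N}(m_0M,\delta)}\delta\Big)\le CL^{4-4s}.
\]
There are $\OO(L^s)$ intervals, so their total contribution is $\OO(L^{2-s})$.
Since $s\ge3$, the lemma follows.
\end{proof}

We can now prove the law of large numbers. Put $\gamma:=\frac\kappa2\log2$ and
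$\vartheta:=\frac14(1-\frac1p)$.

\begin{prop}\label{prop:LLN}
Let $K<K'\le2K$, and let $2^\nu$ be good for $K\le\nu<K'$. Then
\[
\big\|Y_{(2^K,2^{K'}]}-\gamma(K'-K)\big\|_1\le CK^{1-\vartheta}.
\]
\end{prop}
\begin{proof}
Let $G=\lceil\sqrt K\rceil$ and $\nu_j=K+jG$. Cut $(2^K,2^{K'}]$ at the points
$2^{\nu_j}$ into $\OO(\sqrt K)$ intervals $I_j\subset(2^{\nu_j},2^{\nu_{j+1}}]$. By
Lemma~\ref{lem:analytic}(i) and (ii), the function to be estimated differs from
$\sum_jY_{I_j}^\circ$ by $\OO(\sqrt K)$ in $L^1$.

Let $P^{(j)}$ be the Poisson operator with $1-r=2^{-\nu_j}$. We have
\[
\|Y^\circ_{I_j}-P^{(j+1)}Y^\circ_{I_j}\|_1\le2,\qquad
\|P^{(j-1)}Y^\circ_{I_j}\|_1\le CG\,(2^{-G}+K^{-1})\le C .
\]
The first bound is Lemma~\ref{lem:analytic}(iv). For the second one we split $I_j$
into at most $G$ intervals $(M,2M]$ by Lemma~\ref{lem:analytic}(iii) and apply
Lemma~\ref{lem:low} to each of them; note that $(1-r)M\ge2^G\ge L^{4s}$. Up to
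another error $\OO(\sqrt K)$, we are thus left with
\[
\sum_j\big(P^{(j+1)}-P^{(j-1)}\big)Y^\circ_{I_j}.
\]
The map $(f_j)\mapsto\sum_j(P^{(j+1)}-P^{(j-1)})f_j$ has norm at most two from
$\ell^1(L^1)$ to $L^1$. The same holds from $\ell^2(L^2)$ to $L^2$, because the
multipliers are nonnegative and their sum telescopes to at most two. By the
Riesz--Thorin theorem and (\ref{Xnu}), the $L^p$ norm of the last sum is at most
\[
2\Big(\sum_j\|Y^\circ_{I_j}\|_p^p\Big)^{1/p}\le CK^{1/(2p)}GK^\varepsilon
\le CK^{1-2\vartheta+\varepsilon}.
\]
We conclude by taking $\varepsilon\le\vartheta$.
\end{proof}

\begin{cor}\label{cor:irr}
If $F/\pi^2$ is irrational, there are integers $n_j'>n_j\to\infty$ such that
$\|\TT(n_j',n_j)\|\to\infty$ in measure on every bounded interval of energies.
\end{cor}
\begin{proof}
Take $\eta=\frac1{10}$ and let $q$ run through the denominators of the convergents
of the irrational number $6\beta$. Then $2^\nu$ is good for
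$\frac59\log_2q\le\nu\le\frac56\log_2q$. Put
\[
K=\lceil\tfrac59\log_2q\rceil,\qquad K'=K+\lceil K^{1-\vartheta/2}\rceil,\qquad
I=(2^K,2^{K'}].
\]
By (\ref{Xnu}) with $\varepsilon<\vartheta/2$, we have
$\sum_{K\le\nu<K'}\|X_\nu\|_1=o(K)$. Combining this with
Proposition~\ref{prop:LLN}, we see that outside a set of $\tau$ of measure $o(1)$,
\[
Y_I\ge\tfrac\gamma2K^{1-\vartheta/2},\qquad \max_{I_0\subset I}\|T_{I_0}\|\le2^{K/10}.
\]
The errors in Proposition~\ref{prop:red} add up to $\OO(2^{-K/3})$ over $I$. For
these $\tau$, (\ref{pert}) therefore gives $\prod_{l\in I}\widetilde B_l=T_I+o(1)$.
Up to bounded factors in $SU(1,1)$ this product is a transfer matrix, and $\tau$ is
an affine function of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The irrationality exponent of $6\beta$ is less than three. Hence the denominators
of its convergents eventually satisfy $q_{j+1}\le q_j^{\,t}$ for some $t<2$. Choose
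$\eta$ with $(1+2\eta)t\le2-2\eta$. The first denominator exceeding $M^{1+2\eta}$
then shows that every large power of two $M$ is good.

Cut $(1,2^K]$ at the points $2^{\lceil K/2^j\rceil}$. By
Lemma~\ref{lem:analytic}(ii) and Proposition~\ref{prop:LLN},
\[
\|K^{-1}Y_{(1,2^K]}-\gamma\|_1\le CK^{-\vartheta}.
\]
This is summable along $K_j=j^m$ if the integer $m$ exceeds $1/\vartheta$.
Furthermore, (\ref{Xnu}) gives
\[
\sum_j\Big\|\frac1{K_j}\sum_{K_j\le\nu<K_{j+1}}X_\nu\Big\|_p^p
\le C\sum_jj^{(m\varepsilon-1)p}<\infty
\]
for small $\varepsilon$. Consequently, for almost every $\tau$,
\begin{equation}\label{ae}
K^{-1}\log\|T_{(1,2^K]}\|\to\gamma,\qquad X_\nu=o(\nu).
\end{equation}

Fix such a $\tau$ and identify $SU(1,1)$ with $SL(2,\R)$. By the deterministic form
of Oseledets' theorem \cite{Ru,LS}, (\ref{ae}) implies that there are vectors
$y_\pm\in\R^2$ with $\det(y_+,y_-)=1$ and
$|T_{(1,2^\nu]}y_\pm|=\ee^{\pm\gamma\nu+o(\nu)}$. The matrix $\Psi_\nu$ with the
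columns $\ee^{\mp\gamma\nu}T_{(1,2^\nu]}y_\pm$ has determinant one and norm
$\ee^{o(\nu)}$.

By Proposition~\ref{prop:red} and (\ref{pert}), the products of the
$\widetilde B_l$ over subintervals of $(2^\nu,2^{\nu+1}]$ differ from those of the
$B(\alpha_l)$ by $\OO(2^{-\nu/4})$. In particular their norms are $\ee^{o(\nu)}$,
and
\[
\Psi_{\nu+1}^{-1}\Big(\prod_{2^\nu<l\le2^{\nu+1}}\widetilde B_l\Big)\Psi_\nu
=\begin{pmatrix}\ee^\gamma&0\\0&\ee^{-\gamma}\end{pmatrix}+\OO(2^{-\nu/5}).
\]
By the discrete Levinson theorem \cite{BL}, a summable perturbation of this
constant diagonal system has solutions of size $\asymp\ee^{\pm\gamma\nu}$. The
transfer matrices within a window are bounded. We thus get solutions with
$|\zeta(x)|=\ee^{\pm\gamma\nu+o(\nu)}$ for $x\asymp4^\nu$, that is,
$|\zeta(x)|=x^{\pm\kappa/4+o(1)}$. Since $\kappa/4=\lambda^2/(8F)$, the theorem is
proved.
\end{proof}

\section{The spectral type}

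To pass from solutions to spectra we adapt an argument of Last and Simon
\cite{LS}. The coupling $\Lambda$ is again arbitrary.

\begin{lem}\label{lem:LS}
Let $\psi_E$ be a measurable family of solutions on $(\frac12,\infty)$ with
amplitudes $\zeta_E$. Let $\mu$ be a measure such that
$\int|\int f\psi_E\,\D x|^2\,\D\mu(E)\le\|f\|^2$ for all compactly supported
$f\in L^2(\frac12,\infty)$. Then for every compact interval $\mathcal{I}$,
\[
\int_{\mathcal{I}}|\zeta_E(n-)|^2\,\D\mu(E)\le Cs_n ,
\]
where $s_n=\sqrt n$ in general and $s_n=1$ if $\Lambda=\Lambda_\lambda$,
$\lambda\neq0$.
\end{lem}
\begin{proof}
In the general case let $W=(n-1,n)$. In the $\delta$ case it suffices to consider
$n=N_l$, by Proposition~\ref{prop:red}, and we let $W=(N_l,N_{l+1})$. In both cases
(\ref{cell}) and that proposition show that every solution satisfies
$\|\psi\|^2\asymp|\zeta(n-)|^2/s_n$, the norm being that of $L^2(W)$.

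Fix $E_0\in\mathcal{I}$. Let $\psi^0$ be the solution at the energy $E_0$ with the
same Cauchy data at $n-$ as $\psi_E$. Variation of constants gives
$\psi_E=\psi^0+(E-E_0)\mathcal{K}\psi_E$ on $W$. The Volterra operator
$\mathcal{K}$ has the kernel $\pm(f_1(x)f_2(y)-f_2(x)f_1(y))$, where $f_1,f_2$ are
the solutions at $E_0$ with amplitudes $1$ and $\ii$ at $n-$. Its Hilbert--Schmidt
norm is bounded uniformly in $n$. Hence $\|\psi_E-\psi^0\|\le\frac12\|\psi^0\|$ for
$|E-E_0|\le c$.

The projection of $\psi_E$ onto the span of $f_1,f_2$ in $L^2(W)$ therefore has
squared norm at least $c|\zeta_E(n-)|^2/s_n$. By the hypothesis, applied to an
orthonormal basis of the span, the $\mu$-integral of this squared norm is at most
two. We finish by covering $\mathcal{I}$ with finitely many intervals of length
$c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
Only the ``only if'' part has to be proved. A Dirichlet condition at $x=\frac12$
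changes the resolvent by an operator of finite rank, and the left halfline has
discrete spectrum. It is thus enough to consider $(\frac12,\infty)$.

The Dirichlet and Neumann Weyl functions of this halfline are $m$ and $-1/m$. Hence
the densities of the absolutely continuous parts of the two spectral measures are
positive on the same set, up to a null set. Let $\varrho(E)$ be their minimum; we
have to show that $\varrho=0$ almost everywhere.

Let $\TT(n)$ map the Cauchy data at $\frac12$ to $\zeta(n-)\in\mathbb{C}=\R^2$. This
map preserves area, so $\|\TT(n',n)\|\le\|\TT(n')\|\,\|\TT(n)\|$.
Lemma~\ref{lem:LS}, applied to both boundary conditions, gives
$\int_{\mathcal{I}}\|\TT(n)\|^2\varrho\,\D E\le Cs_n$. Therefore
\begin{equation}\label{tight}
\int_{\mathcal{I}}\|\TT(n',n)\|\,\varrho(E)\,\D E\le Cs_{n'},\qquad n<n'.
\end{equation}
If $\Lambda=\Lambda_\lambda$ with $\lambda\ne0$ and $F/\pi^2$ is irrational, then
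Corollary~\ref{cor:irr} and Fatou's lemma give $\varrho=0$ almost everywhere.

For the other couplings the spectral gaps act as barriers, as in \cite{SS,AEL}. In
the variables $(k^{1/2}\psi,k^{-1/2}\psi')$, the matrix $\TT(n+1,n)$ is, by
(\ref{cell}),
\[
\left[\begin{pmatrix}\cos k&\sin k\\-\sin k&\cos k\end{pmatrix}+\OO(1/k)\right]
\begin{pmatrix}\Lambda_{11}&k\Lambda_{12}\\ \Lambda_{21}/k&\Lambda_{22}\end{pmatrix},
\qquad k=k(n).
\]
If $\Lambda_{12}=0$ and $\Lambda_{11}=\theta\ne\pm1$, it is close to
$\operatorname{diag}(\theta,1/\theta)$ when $k$ is close to $2\pi l$. If
$\Lambda_{12}\ne0$, its quotient by $k$ is close to
$\operatorname{diag}(0,-\Lambda_{12})$ when $k$ is close to $2\pi l+\frac\pi2$. In
either case these matrices preserve a fixed cone around a coordinate axis and
expand its vectors by a factor at least $1+c$. The condition on $k$ holds for at
least $cl$ consecutive vertices $n\asymp l^2$, which can be chosen independently of
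$E\in\mathcal{I}$. The transfer matrix across them has norm at least $\ee^{cl}$,
while $s_{n'}=\OO(l)$. So (\ref{tight}) again gives $\varrho=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
Fix $E$. By Proposition~\ref{prop:red} the transfer matrices remain bounded across
the windows $W_j$ with $l\le j\le l+\sqrt l$, whose total length is
$\asymp l^{3/2}$. Take a solution with amplitude of order one there and cut it off
smoothly on this length scale. The resulting function $f$ has
$\|f\|^2\asymp l^{1/2}$ and $\|(H_g-E)f\|^2=\OO(l^{-1/2})$. Hence $\sigma(H_g)=\R$.

For $E\notin\Sigma$ let $\psi_E$ be the solution of the equation for $H_g$ which is
square integrable at $-\infty$ and has $\psi_E(0)=1$. The Green function of $H_g$ at
the origin is $(\lambda+g-m_+-m_-)^{-1}$, where $m_\pm$ are the Weyl functions of
the two halflines. Let $\mu_g$ be the measure in its Herglotz representation.
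Since $m_-$ is real and analytic on $\R\setminus\Sigma$, the eigenfunction
expansion $f\mapsto\int f\psi_E\,\D x$ identifies the part of $H_g$ in
$\R\setminus\Sigma$ with multiplication by $E$ in $L^2(\R\setminus\Sigma,\mu_g)$.

By spectral averaging \cite{SW}, $\int\mu_g\,\D g$ is the Lebesgue measure. For
almost every $g$, the exceptional set of Theorem~\ref{thm:growth} therefore has
$\mu_g$-measure zero. Fix such a $g$. Lemma~\ref{lem:LS} shows that
$\sum_\nu\nu^{-2}|\zeta_E(2^\nu-)|^2$, taken over large $\nu$, converges for
$\mu_g$-almost every $E\notin\Sigma$. For these energies $\psi_E$ cannot be a
growing solution, so it is the decaying one. By (\ref{cell}),
\[
\int_n^{n+1}\psi_E^2\,\D x=n^{-(1+\kappa)/2+o(1)},\qquad n\to+\infty .
\]

If $F<\lambda^2/2$, then $\kappa>1$, and $\mu_g$-almost every $E\notin\Sigma$ is an
eigenvalue. Since $\Sigma$ is countable, the spectrum is pure point.

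If $F>\lambda^2/2$, then $\kappa<1$, and $\psi_E\notin L^2$ for $\mu_g$-almost
every $E\notin\Sigma$. Thus $\mu_g$ has no atoms outside $\Sigma$. The resolvents of
$H_g$ and $H$ differ by an operator of rank at most one, so $H_g$ has no absolutely
continuous spectrum by Theorem~\ref{thm:ac}. Its spectrum in $\R\setminus\Sigma$ is
therefore purely singular continuous.
\end{proof}

\end{document}
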